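\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{lemma}[theor]{Lemma}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\gad}{\gamma_{\mathrm{decay}}}

\begin{document}

\title[Universal bounds for the decay rate]{Universal upper bounds for the decay rate of damped waves in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35L05; Secondary 35P15, 93D23, 47A56}
\keywords{damped wave equation; optimal damping; exponential decay; eigenvalue bounds}

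\maketitle

\begin{abstract}
Let $u_{tt}-\Delta u+a(x)u_t=0$ in an open set $\Om\subset\BR^d$ of finite measure, with Dirichlet conditions. Castro and Cox showed that for $d=1$ a suitable choice of $a\ge0$ makes the exponential decay rate as large as one wishes. We prove that this is impossible for every $d\ge2$. The rate is bounded, independently of $a$, in terms of the volume and the fundamental frequency of $\Om$. On convex sets, constant damping is optimal up to a dimensional factor. We also obtain a lower bound of Weyl order for the number of eigenvalues, uniform over all dampings, and we extend it to dissipative boundary feedback.
\end{abstract}

\noindent{\sc Highlights:}
\begin{itemize}
\item The optimal damping problem has a finite value in every dimension $d\ge2$.
\item No regularity is required of the domain, and the damping is only assumed to be locally integrable.
\item No damping can expel more than a fixed proportion of the eigenvalues from a large disk.
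\end{itemize}

\section{Introduction}

A designer who stabilizes a vibrating body by friction has to decide how the friction is distributed. Too little of it leaves the body oscillating, and too much makes it creep slowly towards rest. This article asks whether a good distribution can make the decay arbitrarily fast.

Let $\Om\subset\BR^d$ be a nonempty open set of finite measure $|\Om|$, and let $0\le a\in L^1_{\rm loc}(\Om)$. The system
\begin{equation}\label{eq:wave}
u_{tt}-\Delta u+a(x)u_t=0\ \text{ in }\Om,\qquad u=0\ \text{ on }\partial\Om
\end{equation}
defines a contraction semigroup $e^{t\cA}$ on the energy space $H^1_0(\Om)\oplus L^2(\Om)$. Its decay rate is
\[
\gad(\Om,a)=-\lim_{t\to\infty}t^{-1}\log\|e^{t\cA}\|\in[0,+\infty].
\]
The \emph{optimal damping problem} concerns the quantity
\[
\Gamma(\Om)=\sup_{a\ge0}\gad(\Om,a).
\]
Let $\om_1^2$ be the first Dirichlet eigenvalue of $\Om$. The best constant damping is $a=2\om_1$, and it gives the rate $\om_1$.

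The case of a string is well studied. Cox and Zuazua \cite{CZ} identified $\gad$ through the spectrum of $\cA$ for dampings of bounded variation. Cox and Overton \cite{CO} studied perturbations of the best constant, and Freitas \cite{F99} found dampings which do better than it. Castro and Cox \cite{CC} then proved that $\Gamma=+\infty$ for an interval. Their dampings approach $a(x)=2/x$ on $(0,1)$, for which all solutions vanish in finite time; see also \cite{FHS}.

Less is known for $d\ge2$. For a given smooth damping, Lebeau \cite{Le} expressed $\gad$ through the spectrum and the averages of $a$ along rays; Asch and Lebeau \cite{AL} studied planar domains numerically. Overdamping estimates go back to Rauch \cite{Ra}. These results leave room for an absorbing layer of Castro--Cox type, such as $a=2/\dist(x,\partial\Om)$, whose average along a ray that hits the boundary is infinite. Kleinhenz and Wang \cite{KW} excluded extinction in finite time for a class of milder singularities. To our knowledge, it has remained open whether $\Gamma(\Om)$ is finite, even for a disk.

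Denote by $\cN(R)$ the number of eigenvalues of $\cA$ in the disk $|s|\le R$, counted with algebraic multiplicity. If the disk contains a point of the spectrum which is not an isolated eigenvalue of finite multiplicity, we put $\cN(R)=+\infty$. By spectral inclusion,
\begin{equation}\label{eq:incl}
\cN(R)>0\quad\Longrightarrow\quad\|e^{t\cA}\|\ge e^{-Rt}\ \text{ for all }t\ge0,\quad\text{and so }\gad\le R.
\end{equation}
The main result is the following.

\begin{theor}\label{thm:main}
Let $d\ge2$. There is a constant $C$, depending only on $d$, such that the following holds for every nonempty open set $\Om\subset\BR^d$ of finite measure.
\begin{enumerate}
\item The optimal decay rate is finite, and
\[
\om_1\le\Gamma(\Om)\le C\,\om_1\,\big(|\Om|\,\om_1^d\big)^{C}.
\]
\item If $\Om$ is convex, then $\om_1\le\Gamma(\Om)\le C\om_1$.
\item There is $R_0=R_0(\Om)$ such that $\cN(R)\ge C^{-1}|\Om|R^d$ for all $R\ge R_0$ and all $0\le a\in L^1_{\rm loc}(\Om)$.
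\end{enumerate}
\end{theor}

In particular, for $d\ge2$ no damping, however singular at the boundary, brings all solutions to rest in finite time. For a \emph{fixed} bounded damping, Weyl's law is classical (see \cite{Sj}). The content of (3) is that $C$ and $R_0$ do not depend on $a$.

The same limitation holds if one also acts on the boundary. Let $\Om$ be a bounded Lipschitz domain and let $\Sigma\subset\partial\Om$ have positive surface measure. Replace the boundary condition in \eqref{eq:wave} by
\begin{equation}\label{eq:bdry}
u=0\ \text{ on }\Sigma,\qquad \partial_nu+Ku_t=0\ \text{ on }\partial\Om\setminus\Sigma.
\end{equation}
Here $K$ is a bounded nonnegative operator on $L^2(\partial\Om)$. It need not be local.

\begin{theor}\label{thm:bdry}
Let $d\ge2$. There are $c>0$ and $R_0$, depending only on $\Om$ and $\Sigma$, such that $\cN(R)\ge cR^d$ for all $R\ge R_0$, all $0\le a\in L^\infty(\Om)$ and all $K\ge0$. In particular, $\gad\le R_0$.
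\end{theor}

For smooth scalar boundary gains, restrictions on the rate come from the high-frequency analysis of Koch and Tataru \cite{KT}. On the other hand, Komornik \cite{Ko} obtained arbitrarily large rates by boundary feedback which uses the whole state.

The method comes from the work of Est\'evez and Yakubovich \cite{EY} on finite-dimensional linear quadratic regulators. They treat the closed-loop eigenvalues as zeros of a matrix function. They split the undamped modes into close and far ones, and they invert the far part because its real part is positive \cite[Section 4]{EY}. By counting zeros, they also show that $m$ strong controls push only $m$ eigenvalues far away. For a single control this bounds the decay rate independently of the gain \cite[Lemma 7 and Corollary 8]{EY}.

A damping has infinite rank, so this count does not apply directly. We show that, unless there are many real eigenvalues, the damping is small on the close modes up to a perturbation of relatively small rank. This step uses that $a$ is a multiplication operator. We then count zeros by comparison with the undamped determinant. That comparison (Lemma~\ref{lm:hopf}) is a local relative of the theorems of Krein and Matsaev on the real and imaginary parts of a Volterra operator \cite{GK}. It is there that the assumption $d\ge2$ is needed. Our constants come from a compactness argument, and we do not compute them.

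Section~\ref{sec:main} proves a general criterion, Theorem~\ref{thm:detailed}. Section~\ref{sec:geom} deduces Theorems~\ref{thm:main} and~\ref{thm:bdry} from it. Section~\ref{sec:ex} contains two examples, Section~\ref{sec:open} some open questions, and Section~\ref{sec:concl} the conclusions.

\section{The main result on the location of the eigenvalues}\label{sec:main}

We treat both problems together. In the Dirichlet case, put $\cV=H^1_0(\Om)$ and $K=0$. In the case \eqref{eq:bdry}, put $\cV=\{u\in H^1(\Om):u|_\Sigma=0\}$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\Om)$. Define the forms
\[
\ell(u,v)=\int_\Om\nabla u\cdot\nabla\bar v,\qquad
\fa(u,v)=\int_\Om au\bar v+\langle Ku,v\rangle_{L^2(\partial\Om)}.
\]
We write $\ell(u)$ for $\ell(u,u)$, and similarly for other forms. The space $\cV$ carries the inner product $\ell$. Let $L$ be the operator in $L^2(\Om)$ associated with $\ell$. Let $\om_1^2\le\om_2^2\le\dots$ be its eigenvalues and $\varphi_j$ real orthonormal eigenfunctions. Put
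\[
N(t)=\#\{j:\om_j\le t\},\qquad E_t(x)=\sum_{\om_j\le t}\varphi_j(x)^2.
\]

Let $\cV_a=\{v\in\cV:\fa(v)<\infty\}$, a dense subspace of $\cV$. The generator acts in $\cV\oplus L^2(\Om)$. By definition, $\cA(u,v)=(v,w)$ if $v\in\cV_a$, $w\in L^2(\Om)$ and
\[
\ell(u,\psi)+\fa(v,\psi)+\langle w,\psi\rangle=0\qquad\text{for all }\psi\in\cV_a.
\]
Taking $\psi=v$ shows that $\cA$ is dissipative, and the Lax--Milgram lemma shows that $I-\cA$ is onto. So $\cA$ generates a contraction semigroup.

\begin{theor}\label{thm:detailed}
For every $d\ge2$ and $\varkappa\ge1$ there is $\eps=\eps(d,\varkappa)\in(0,\frac12]$ with the following property. Let $R>0$, let $\chi\in H^1_0(\Om)$ satisfy $0\le\chi\le1$, and suppose that $V=\|\chi\|^2>0$. Assume that
\begin{gather}
E_R\le\varkappa R^d\ \text{ a.e.},\qquad N(t)\le\varkappa Vt^d\ \text{ for }0<t\le R,\label{eq:H1}\\
\ell(\chi)\le\eps VR^2,\qquad \int_\Om(1-\chi)E_R\le\eps VR^d.\label{eq:H2}
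\end{gather}
Then $\cN(R)\ge\eps VR^d$ for every damping.
\end{theor}

Condition \eqref{eq:H2} says that the modes of frequency at most $R$ live mainly where a slowly varying cutoff $\chi$ is close to $1$.

The statement is invariant under dilations of space and time, so we take $R=1$. The proof needs four lemmas. In the first three we assume \eqref{eq:H1} and \eqref{eq:H2} for some $\eps\le1$, and we assume that
\[
m=\cN(1)<\infty.
\]
The letter $C$ will denote constants which depend only on $d$ and $\varkappa$.

\subsection{The real eigenvalues}

Put
\[
p_s(u,v)=\ell(u,v)+s\,\fa(u,v)+s^2\langle u,v\rangle.
\]
We use the Gohberg--Sigal multiplicity of a zero of a holomorphic Fredholm operator function \cite{GS}. It is unchanged when the function is multiplied on either side by an invertible holomorphic function, or when an identity block is added. For a matrix function it is the order of the zero of the determinant. For $I-s\cA^{-1}$ it is the algebraic multiplicity of the eigenvalue $s$ of $\cA$.

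The counting argument in the next lemma is familiar from the study of overdamping; compare \cite{F96}.

\begin{lemma}\label{lm:real}
The form $\fa$ is bounded on $\cV$. The operator function $M(s)$ on $\cV$ that represents $p_s$ is Fredholm for $|s|\le1$ and has exactly $m$ zeros there. For $0<t\le1$, the negative spectral subspace of $M(-t)$ has dimension at most $m$.
\end{lemma}

\begin{proof}
Since $m<\infty$, the operator $\cA-s$ is Fredholm for $|s|\le1$. The range of $\cA$ is therefore closed and of finite codimension, and it lies in $\cV_a\oplus L^2(\Om)$. Hence $\cV_a$ is closed, so that $\cV_a=\cV$. By the closed graph theorem, $\fa(u,v)=\ell(Bu,v)$ for a bounded operator $B\ge0$ on $\cV$.

It follows that $\cA$ is invertible, with $\cA^{-1}(f,g)=(-Bf-L^{-1}g,\,f)$. If $J:\cV\to L^2(\Om)$ is the inclusion, then
\[
I-s\cA^{-1}=\begin{pmatrix}I+sB&sL^{-1}\\-sJ&I\end{pmatrix}.
\]
The Schur complement of the lower right block is $I+sB+s^2L^{-1}J=M(s)$. This proves the second assertion.

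The operators $M(-t)$, $0\le t\le1$, form a norm continuous path of self-adjoint Fredholm operators which starts at $I$. Let $n_-(t)$ be the dimension of the negative spectral subspace. For $t$ near $t_0$,
\[
n_-(t_0)\le n_-(t)\le n_-(t_0)+\dim\ker M(-t_0).
\]
The dimensions of these kernels add up to at most $m$. Thus $n_-(t)\le m$.
\end{proof}

Taking $t=1$, we obtain a closed subspace $Y\subset\cV$ of codimension at most $m$ such that
\begin{equation}\label{eq:Y}
\fa(u)\le\ell(u)+\|u\|^2,\qquad u\in Y.
\end{equation}

\subsection{The damping on the close modes}

Let $\cC_0$ be the span of the \emph{close modes}, that is, of the $\varphi_j$ with $\om_j\le1$. Put $\sigma=1+d\pi^2/4$.

\begin{lemma}\label{lm:local}
Let $1\le\rho\le\eps^{-1/2}$ and $0<\delta\le1$.
\begin{enumerate}
\item One has $N(\sqrt{2\sigma}/\rho)\ge2^{-d-1}V\rho^{-d}$.
\item There is a subspace $\cC_1\subset\cC_0$ on which $\fa(u)\le\delta\|u\|^2$ and whose codimension in $\cC_0$ is at most
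\[
m+C\delta^{-1}\big(V/\rho+m\rho^d\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi(x)=\prod_i\cos(\pi x_i/2)$ on $[-1,1]^d$, and $\psi=0$ elsewhere. For $z\in\BZ^d$, put $\psi_z(x)=\psi(x/\rho-z)$ and $u_z=\chi\psi_z\in H^1_0(\Om)$. We have
\[
\sum_z\psi_z^2=1,\qquad \sum_z|\nabla\psi_z|^2=\frac{d\pi^2}{4\rho^2}\quad\text{a.e.}
\]
Since $\ell(\chi)\le V\rho^{-2}$, it follows that
\begin{equation}\label{eq:ims}
\sum_z\|u_z\|^2=V,\qquad \sum_z\ell(u_z)\le\sigma V\rho^{-2},\qquad \|u_z\|^2\le\rho^d.
\end{equation}
Functions $u_z$ whose indices lie in one class modulo $2\BZ^d$ have essentially disjoint supports and zero traces. So they are mutually orthogonal for $\ell$, for $\fa$ and in $L^2(\Om)$.

(1) By \eqref{eq:ims}, the indices with $\ell(u_z)>2\sigma\rho^{-2}\|u_z\|^2$ contribute at most $V/2$ to $\sum\|u_z\|^2$. Hence at least $V/(2\rho^d)$ of the other $u_z$ are nonzero. Choose the class modulo $2\BZ^d$ which contains most of them, and apply the min-max principle.

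(2) Call $z$ \emph{heavy} if $p_{-1/\rho}(u_z)<0$, and \emph{light} otherwise. By Lemma~\ref{lm:real} and orthogonality, each class contains at most $m$ heavy indices. Let $S$ be the union of the supports of the heavy $\psi_z$, so that $|S|\le4^dm\rho^d$. Put
\[
\zeta=\sum_{z\text{ light}}\psi_z^2,\qquad \eta=1-\chi\zeta.
\]
Then $0\le\zeta\le1$, $|\nabla\zeta|\le C$, and $\zeta=1$ outside $S$. For light $z$ we have $\fa(u_z)\le\rho\,\ell(u_z)+\rho^{-1}\|u_z\|^2$. Since $\zeta^2\le\zeta$, \eqref{eq:ims} gives
\begin{equation}\label{eq:light}
\int_\Om a(\chi\zeta)^2\le\sum_{z\text{ light}}\fa(u_z)\le(\sigma+1)V/\rho.
\end{equation}
Also $0\le\eta\le\min(1,\,1-\chi+1_S)$. So \eqref{eq:H1} and \eqref{eq:H2} give
\begin{equation}\label{eq:eta}
\int_\Om\eta^2E_1+\|\nabla\eta\|^2\le C\big(\eps V+m\rho^d\big).
\end{equation}

Every $u\in\cC_0$ is bounded, by \eqref{eq:H1}. Therefore $\chi\zeta u\in H^1_0(\Om)$, and $\eta u,\ \eta^2u\in\cV$. If $\eta u\in Y$, then \eqref{eq:Y} yields
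\[
\fa(u)\le2\fa(\chi\zeta u)+2\fa(\eta u)\le q(u),
\]
where
\[
q(u)=2\int_\Om a(\chi\zeta)^2|u|^2+2\ell(\eta u)+2\|\eta u\|^2.
\]
Testing the eigenvalue equation against $\eta^2\varphi_j$, we get
\[
\ell(\eta\varphi_j)=\om_j^2\|\eta\varphi_j\|^2+\|\varphi_j\nabla\eta\|^2.
\]
Sum over $\om_j\le1$ and use \eqref{eq:H1}, \eqref{eq:light}, \eqref{eq:eta} and $\eps\le1/\rho$. This shows that the trace of the nonnegative form $q$ on $\cC_0$, with respect to the $L^2$ inner product, is at most $C(V/\rho+m\rho^d)$. Hence $q(u)\le\delta\|u\|^2$ on a subspace of codimension at most $C\delta^{-1}(V/\rho+m\rho^d)$. Its intersection with $\{u\in\cC_0:\eta u\in Y\}$ is the required $\cC_1$.
\end{proof}

\subsection{The function $\Phi$ and its zeros}

Take $\cC_1$ from Lemma~\ref{lm:local}, and put
\[
n=\dim\cC_1,\qquad k=m+\dim\cC_0-n.
\]
Choose an $L^2$-orthonormal basis $e_1,\dots,e_n$ of $\cC_1$ which diagonalizes $\ell$, and write $\ell(e_j)=\mu_j^2$ with $0<\mu_j\le1$. By the min-max principle,
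\begin{equation}\label{eq:interlace}
N(t)-k\le\#\{j:\mu_j\le t\}\le N(t),\qquad 0<t\le1.
\end{equation}

\begin{lemma}\label{lm:det}
There is a function $D$, holomorphic in $|s|<\frac14$ and with at most $m$ zeros there, such that
\begin{align}
\log|D(s)|&\le\sum_{j=1}^n\log\big(|\mu_j^2+s^2|+\delta\big)+4k+\frac{33\sqrt{kn}}{\delta},&&|s|<\tfrac14,\label{eq:upper}\\
\log|D(t)|&\ge\sum_{j=1}^n\log(\mu_j^2+t^2)+2k\log t,&&0<t<\tfrac14.\label{eq:lower}
\end{align}
\end{lemma}

\begin{proof}
Put $\|u\|_*^2=p_1(u)$. This is an equivalent norm on $\cV$, and $|p_s(u,v)|\le\|u\|_*\|v\|_*$ for $|s|\le1$. Define the \emph{far} subspace
\[
\cF=\{f\in Y:\ f\perp\cC_0\},
\]
where orthogonality in $L^2(\Om)$ and for $\ell$ mean the same thing. For $f\in\cF$ we have $\|f\|^2\le\ell(f)$. By \eqref{eq:Y}, $\fa(f)\le2\ell(f)$, and so $\|f\|_*^2\le4\ell(f)$. Thus the far part has a positive real part:
\[
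\Re p_s(f)\ge\big(1-\tfrac12-\tfrac1{16}\big)\ell(f)\ge\tfrac1{10}\|f\|_*^2,\qquad f\in\cF,\quad|s|<\tfrac14.
\]
By the Lax--Milgram lemma, for each $u\in\cV$ there is a unique $f_s(u)\in\cF$ such that $p_s(u+f_s(u),f)=0$ for all $f\in\cF$. It is holomorphic in $s$, and
\begin{equation}\label{eq:fs}
\|f_s(u)\|_*\le10\sup\big\{|p_s(u,f)|:\ f\in\cF,\ \|f\|_*\le1\big\}.
\end{equation}
The form $\phi_s(u,v)=p_s(u+f_s(u),v)$ therefore satisfies $|\phi_s(u,v)|\le11\|u\|_*\|v\|_*$.

Let $\cE$ be the $p_1$-orthogonal complement of $\cC_1+\cF$ in $\cV$. Its dimension is at most $k$. Append a $p_1$-orthonormal basis of $\cE$ to $e_1,\dots,e_n$, and put
\[
\Phi(s)=\big(\phi_s(e_j,e_i)\big)_{i,j},\qquad D(s)=\det\Phi(s).
\]
In the direct sum $\cV=(\cC_1+\cE)\dotplus\cF$, the matrix $\Phi(s)$ is the Schur complement of the invertible far block of $p_s$. By Lemma~\ref{lm:real}, $D$ has at most $m$ zeros. Since $\|u\|_*^2\le3\|u\|^2$ on $\cC_1$, we also have $\|\Phi(s)\|\le33$.

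Let $u,v\in\cC_1$. For $f\in\cF$ one has $p_s(u,f)=s\,\fa(u,f)$. So \eqref{eq:fs} gives $\|f_s(u)\|_*\le\frac52\sqrt\delta\,\|u\|$, and
\[
\big|\phi_s(u,v)-\ell(u,v)-s^2\langle u,v\rangle\big|=\big|s\,\fa(u+f_s(u),v)\big|\le\delta\|u\|\|v\|.
\]
Consequently, for $j\le n$ the $j$th column of $\Phi(s)$ has norm at most $|\mu_j^2+s^2|+\delta+\beta_j$, where $\beta_j$ is the norm of its part in the rows that correspond to $\cE$. There are at most $k$ such rows. Hence $\sum\beta_j^2\le33^2k$ and $\sum\beta_j\le33\sqrt{kn}$. Hadamard's inequality gives
\[
|D(s)|\le33^k\prod_{j=1}^n\big(|\mu_j^2+s^2|+\delta+\beta_j\big).
\]
Now \eqref{eq:upper} follows from $\log(x+\delta+\beta)\le\log(x+\delta)+\beta/\delta$, valid for $x,\beta\ge0$.

For $0<t<\frac14$ the form $p_t$ is positive, and $\phi_t(u)=\min_{f\in\cF}p_t(u+f)$. If $u\in\cC_1$, this is at least $\ell(u)+t^2\|u\|^2$, because $\fa\ge0$ and $\cF\perp\cC_0$. So the upper left $n\times n$ block of $\Phi(t)$ has determinant at least $\prod(\mu_j^2+t^2)$. The Schur complement of this block is the form on $\cE$ given by
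\[
e\mapsto\min_{g\in\cC_1+\cF}p_t(e+g)\ \ge\ t^2\min_{g\in\cC_1+\cF}\|e+g\|_*^2=t^2\|e\|_*^2.
\]
Its determinant is at least $t^{2k}$, and \eqref{eq:lower} follows.
\end{proof}

The last lemma shows that, in the limit, a function without zeros cannot obey both \eqref{eq:upper} and \eqref{eq:lower}.

\begin{lemma}\label{lm:hopf}
Let $\nu$ be a finite positive measure on $[0,1]$. Suppose that $\nu([0,t])>0$ for all $t>0$ and that $\nu([0,t])=o(t)$ as $t\to0$. Put
\[
U(s)=\int\log|\om^2+s^2|\,d\nu(\om).
\]
Then no harmonic function $h$ in the disk $|s|<\frac14$ satisfies both $h\le U$ a.e.\ and $h\ge U$ on the interval $(0,\frac14)$.
\end{lemma}

\begin{proof}
Suppose that $h$ exists. The function $U$ is harmonic off the imaginary axis, and $U(-\bar s)=U(s)$. By continuity, $h\le U$ off that axis. In the right half-disk, $U-h$ is a nonnegative harmonic function with a zero. Hence $h=U$ there.

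Put $w(s)=h(s)-h(-\bar s)$. This function is harmonic in the disk and vanishes on the imaginary axis. In the right half-disk,
\[
w(s)=U(-\bar s)-h(-\bar s)\ge0.
\]
Its normal derivative at the origin is
\[
\partial_xw(0)=2\lim_{t\to0^+}U'(t)=2\lim_{t\to0^+}\int\frac{2t}{\om^2+t^2}\,d\nu(\om)=0,
\]
since $\nu([0,t])=o(t)$. By Hopf's lemma, $w\equiv0$. Thus $U=h$ in the left half-disk as well, and $\Delta U=0$ in the whole disk in the sense of distributions. But $\Delta U/2\pi$ is the sum of the images of $\nu$ under the maps $\om\mapsto\pm i\om$. So $\nu([0,\frac14))=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detailed}]
Suppose that the theorem fails for some $d$ and $\varkappa$. Then for every integer $i\ge2$ there is a system which satisfies \eqref{eq:H1} and \eqref{eq:H2} with $R=1$ and $\eps=1/i$, and for which $m_i<V_i/i$. Apply Lemmas~\ref{lm:local} and~\ref{lm:det} to it with
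\[
\rho_i=i^{1/(2d)},\qquad \delta_i=\rho_i^{-1/4}.
\]
Since $m_i\rho_i^d\le V_i/\rho_i$, we get $k_i\le CV_i\rho_i^{-3/4}$. Also $n_i\le\varkappa V_i$. Therefore
\begin{equation}\label{eq:small}
\delta_i\to0,\qquad \frac{m_i}{V_i}\to0,\qquad \frac{k_i}{V_i}\to0,\qquad \frac{\sqrt{k_in_i}}{\delta_iV_i}\to0.
\end{equation}

Let $\nu_i$ be the measure on $[0,1]$ which puts the mass $1/V_i$ at each $\mu_j$. After passing to a subsequence, $\nu_i$ converges weakly to a measure $\nu$. By \eqref{eq:H1} and \eqref{eq:interlace}, $\nu([0,t))\le\varkappa t^d$ for $t\le1$. This is $o(t)$, because $d\ge2$. For fixed $\rho\ge\sqrt{2\sigma}$, Lemma~\ref{lm:local}(1) applies for all large $i$. Together with \eqref{eq:interlace}, it gives
\[
\nu\big([0,\sqrt{2\sigma}/\rho]\big)\ge2^{-d-1}\rho^{-d}>0.
\]
So $\nu$ satisfies the hypotheses of Lemma~\ref{lm:hopf}. Let $U$ be the function defined there.

The functions $h_i=V_i^{-1}\log|D_i|$ are subharmonic in $|s|<\frac14$. By \eqref{eq:upper} and \eqref{eq:small}, they are uniformly bounded above. Moreover, \eqref{eq:upper}, \eqref{eq:lower} and \eqref{eq:small} give
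\[
\limsup_i h_i(s)\le U(s)\quad(\Re s\ne0),\qquad
\liminf_i h_i(t)\ge U(t)>-\infty\quad(0<t<\tfrac14).
\]
We use the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Ho}. It says that a sequence which is uniformly bounded above on a domain, and does not tend to $-\infty$ locally uniformly, has a subsequence that converges in $L^1_{\rm loc}$ to a subharmonic function $h$. Along this subsequence, $\limsup h_i\le h$ everywhere, with equality a.e.

Thus $h\le U$ a.e., and $h\ge U$ on $(0,\frac14)$. Finally, the measure $\Delta h_i$ has mass at most $2\pi m_i/V_i$, which tends to $0$. Hence $h$ is harmonic. This contradicts Lemma~\ref{lm:hopf}.
\end{proof}

\section{Estimates of the decay rate in terms of the domain}\label{sec:geom}

It remains to choose $\chi$. We first bound $E_t$. In the Dirichlet case, the heat kernel $G_\tau(x,y)$ of $L$ satisfies $0\le G_\tau\le(4\pi\tau)^{-d/2}$; see \cite{Da}. The functions $v_\tau=e^{-\tau L}1$ take values in $[0,1]$ and decrease with $\tau$. Taking $\tau=1/(2t^2)$ and using $e\,(2\pi)^{-d/2}<1$, we get
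\begin{equation}\label{eq:heat}
E_t(x)\le e\int_\Om G_\tau(x,y)^2\,dy\le t^d\,v_{1/(2t^2)}(x)\le t^d.
\end{equation}
In the case \eqref{eq:bdry}, the extension theorem and Poincar\'e's inequality give Nash's inequality
\[
\|u\|^{2+4/d}\le C_{\Om,\Sigma}\,\ell(u)\,\|u\|_{L^1}^{4/d},\qquad u\in\cV.
\]
For a symmetric Markov semigroup this implies $G_\tau\le C'_{\Om,\Sigma}\,\tau^{-d/2}$ for all $\tau>0$ \cite[Section 2.4]{Da}. So in both cases
\[
E_t\le\varkappa_0t^d,\qquad N(t)\le\varkappa_0|\Om|t^d\qquad(t>0).
\]
Here $\varkappa_0=1$ in the Dirichlet case, and $\varkappa_0=\varkappa_0(\Om,\Sigma)\ge1$ in the other.

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts (2) and (3), and of Theorem~\ref{thm:bdry}]
Put $\eps=\eps(d,2\varkappa_0)$. Choose $\chi\in H^1_0(\Om)$ with $0\le\chi\le1$ and
\begin{equation}\label{eq:chi}
\int_\Om(1-\chi)\le\frac{\eps}{2\varkappa_0}|\Om|.
\end{equation}
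Since $\chi^2\ge1-2(1-\chi)$, we have $V\ge|\Om|/2$. Thus \eqref{eq:H1} holds with $\varkappa=2\varkappa_0$, and \eqref{eq:H2} holds whenever
\[
R\ge R_0:=\Big(\frac{2\,\ell(\chi)}{\eps|\Om|}\Big)^{1/2}.
\]
For these $R$, Theorem~\ref{thm:detailed} gives $\cN(R)\ge\frac\eps2|\Om|R^d$. This proves part (3) and Theorem~\ref{thm:bdry}.

Now let $\Om$ be convex, with inradius $r$. Put $b=\eps r/(2d)$ and $\chi(x)=\min(1,\dist(x,\partial\Om)/b)$. The image of $\Om$ under the homothety of ratio $1-b/r$ about the center of a largest inscribed ball lies at distance at least $b$ from $\partial\Om$. Hence $\int(1-\chi)\le db|\Om|/r$, which is \eqref{eq:chi}. Also $\ell(\chi)\le|\Om|/b^2$, so that $R_0\le C/r$. For convex sets, $\om_1\ge\pi/(2r)$ \cite{Pr}. By \eqref{eq:incl}, $\Gamma(\Om)\le C\om_1$. The lower bound comes from constant damping (Section~\ref{sec:ex}).
\end{proof}

To remove all dependence on the boundary, we take for $\chi$ a solution of the heat equation and find $R$ by the pigeonhole principle.

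\begin{proof}[Proof of Theorem~\ref{thm:main}, part (1)]
Put $\eps=\eps(d,2)$ and $T=4/\eps$. The heat content
\[
H(\tau)=\int_\Om v_\tau=\sum_je^{-\tau\om_j^2}\langle1,\varphi_j\rangle^2
\]
decreases with $\tau$ and is at most $|\Om|$. We may take $\varphi_1\ge0$. By \eqref{eq:heat}, $\varphi_1^2\le\om_1^d$. Therefore
\[
|\Om|\om_1^d\ge1,\qquad \langle1,\varphi_1\rangle\ge\om_1^{-d/2},\qquad H(\om_1^{-2})\ge e^{-1}\om_1^{-d}.
\]
Put $\tau_i=\om_1^{-2}(2T)^{-i}$. Since $H(\tau_i)/H(\tau_0)\le e|\Om|\om_1^d$ for all $i$, there is an index $i\ge1$ such that
\[
H(\tau_i)\le(1+\eps)H(\tau_{i-1}),\qquad i\le1+\frac{\log(e|\Om|\om_1^d)}{\log(1+\eps)}.
\]
Let $R=(2\tau_i)^{-1/2}$. Then $R\le C\om_1(|\Om|\om_1^d)^C$, with $C$ depending only on $d$. By \eqref{eq:incl}, it suffices to prove that $\cN(R)>0$.

After a dilation we may assume that $R=1$, so that $H(\frac12)\le(1+\eps)H(T)$. Take $\chi=v_{T/2}\in H^1_0(\Om)$. Then $V=H(T)$ and $H(\frac12)\le2V$. For $t\le1$, \eqref{eq:heat} gives $E_t\le t^dv_{1/2}$, and so \eqref{eq:H1} holds with $\varkappa=2$. Next,
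\[
\ell(\chi)=\sum_j\om_j^2e^{-T\om_j^2}\langle1,\varphi_j\rangle^2\le\frac2T\,H\Big(\frac T2\Big)\le\eps V.
\]
Finally,
\[
\int_\Om(1-\chi)E_1\le\int_\Om(1-v_{T/2})\,v_{1/2}=H\Big(\frac12\Big)-H\Big(\frac{T+1}2\Big)\le\eps V.
\]
So \eqref{eq:H2} holds, and Theorem~\ref{thm:detailed} gives $\cN(R)>0$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Constant damping}
Let $a=2\om_1$. The substitution $u=e^{-\om_1t}w$ turns \eqref{eq:wave} into $w_{tt}+(L-\om_1^2)w=0$. Its solutions grow at most linearly in the energy norm, and $w=\varphi_1$ is one of them. Hence $\gad=\om_1$, which gives the lower bounds in Theorem~\ref{thm:main}.

For $a=0$ we have $\cN(R)=2N(R)\le2|\Om|R^d$. So the order of the bound in Theorem~\ref{thm:main}(3) cannot be improved.

\subsection{A string with an absorbing end}
Take $\Om=(0,1)$ and $a=0$, with $u(0)=0$ and $u_x(1)+Ku_t(1)=0$. The eigenvalues are the zeros of $\cosh s+K\sinh s$. For $K=0$ they lie on the imaginary axis. For $K=1$ the function equals $e^s$, and there are none.

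As $R\to\infty$, the normalized logarithms of these two functions satisfy
\[
R^{-1}\log|\cosh Rs|\to|\Re s|\quad(\Re s\ne0),\qquad R^{-1}\log|e^{Rs}|=\Re s.
\]
Thus $|\Re s|$ has a harmonic minorant which agrees with it in the right half-plane. Lemma~\ref{lm:hopf} does not apply, because the frequencies of a string have positive density at the origin. For $d\ge2$ their density there is zero.

\section{Some open questions}\label{sec:open}

\textbf{Question 1.} Does $\Gamma(\Om)\le C_d\,\om_1$ hold for every open set in dimension $d\ge2$? Theorem~\ref{thm:main} proves this for convex sets. In general it leaves a factor which depends on $|\Om|\om_1^d$.

\medskip

\textbf{Question 2.} Is the decay rate still bounded if $a$ may change sign? The positivity of $\fa$ is used in Lemmas~\ref{lm:local} and~\ref{lm:det}.

\medskip

\textbf{Question 3.} What is the value of $\Gamma(\Om)$ for a disk, and is the supremum attained?

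\section{Conclusions}\label{sec:concl}

\begin{itemize}
\item Arbitrarily fast decay by viscous damping occurs only in dimension one.
\item For $d\ge2$, the gain over constant damping is bounded in terms of $d$ and $|\Om|\om_1^d$. For convex bodies it is bounded in terms of $d$ alone.
\item Dissipative velocity feedback on the boundary, even a nonlocal one, does not remove this limitation.
\end{itemize}

\end{document}
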